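\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\LS}{\mathcal{LS}}

\begin{document}

\title[Large stabilizer modules for oligomorphic groups]{Large stabilizer modules for oligomorphic groups: finite length and the ascending chain condition}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study an analogue of the large annihilator category of Penkov and Serganova for oligomorphic permutation groups. If the algebraically closed sets of imaginaries of a countably categorical structure form a distributive lattice with finite intervals, we prove that the permutation modules of its automorphism group have finite length over every field, and we classify the simple modules with open stabilizers. This gives the finite length property for all homogeneous structures in a finite relational language which have free amalgamation or a simple theory, and for the generic partial order. We then construct an oligomorphic group whose permutation module is not noetherian over any nonzero commutative ring. This answers a question of Camina and Evans in the negative, and yields a countably categorical structure with no nice enumeration.
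\end{abstract}

\maketitle

\medskip\noindent{\footnotesize 2020 AMS Subject classification: Primary 20B27, 20C07, 03C35}\\
\noindent{\footnotesize Keywords: oligomorphic group, permutation module, large annihilator condition, finite length, ascending chain condition, homogeneous structure.}

\section{Introduction}

Let $G$ be a group of permutations of a countable set $M$ with finitely many orbits on $M^n$ for every $n$. Such groups are called oligomorphic. Examples are the automorphism groups of an infinite set, of the ordered set $\mathbb Q$, of the random graph, and of a countable vector space over a finite field. For a field $k$, the $G$-modules $k[M^n]$ are finitely generated, and one may ask how closely they resemble finite-dimensional modules. The two basic questions are the following.
\begin{enumerate}[(a)]
\item Does $k[M^n]$ always satisfy the ascending chain condition on submodules?
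\item Does $k[M^n]$ have finite length when $G$ is the automorphism group of a homogeneous structure in a finite relational language?
\end{enumerate}
Question (a) goes back to Camina and Evans \cite{CE}. Question (b) comes from the work \cite{BFKM} on weighted register automata. Both are discussed in \cite{E}.

The classical approach to (a) uses the nice enumerations of Ahlbrandt and Ziegler \cite{AZ}. It applies to vector spaces over finite fields, for which the length can be infinite. Finite length was known for the infinite symmetric group \cite{CE}, \cite{G} and for $\Aut(\mathbb Q,<)$ \cite{BFKM}. The closest results known to us are those of Evans \cite{E} on Ramsey structures, and of Yang, Boja\'nczyk and Klin \cite{YBK}. The latter paper answers (b) for free amalgamation classes in a binary language, possibly with a generic order. In characteristic zero it also treats structures approximated by finite structures with few orbits.

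There is a parallel theory for the Lie algebras $\mathfrak{sl}(\infty)$, $\mathfrak o(\infty)$, $\mathfrak{sp}(\infty)$. In \cite{PS}, Penkov and Serganova study a category $\mathcal{OLA}$ of modules in which each vector is annihilated by a subalgebra of finite corank, and prove that its finitely generated objects have finite length. They use this large annihilator condition in two ways. First, selecting the vectors with prescribed annihilators defines functors, some of which are exact, and these serve to compare and measure modules. Second, the annihilator of a vector reduces an infinite family of raising operators to a finite one, so that finitely many steps lead to a highest weight vector.

Our purpose is to study questions (a) and (b) in an analogous setting. We work in the category $\mathcal{LS}$ of $G$-modules in which every vector has a large, that is open, stabilizer. A role similar to that of the raising operators is played by differences $1-g$, where $g$ is chosen in the stabilizer of all the vectors that we wish to remove.

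In Section 3 we record a homological finiteness property valid for all oligomorphic groups. In Section 4 we assume that $G$ is distributive, in the sense of Section 2. We show that a bounded number of differences isolates the top part of any vector, and deduce that certain functors $\Phi_A$ and $D_A$ are exact. The main result of that section, Theorem \ref{finitelength}, states that finitely generated objects of $\LS$ have finite length over any field. Section 5 applies this to (b). We obtain a positive answer for free amalgamation classes of any arity, with or without a generic order, for the generic partial order, and for all structures with a simple theory. We do not settle (b) in full: tree-like structures, for instance, are not covered.

In Section 6 we settle (a). Without distributivity there may be no bound on the number of differences needed. We build a group for which differences of distinct orders are independent of one another, and show in Theorem \ref{counter} that the answer to (a) is negative over every field.

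Some of our tools have other precedents. For the symmetric group, the functors $D_A$ are versions of the iterated derivatives of FI-modules \cite{ChE}. Alternating sums over duplicated points are used in \cite{BFKM}, \cite{E} and \cite{YBK}. Our list of simple modules has the same shape as Tsankov's list of irreducible unitary representations \cite{T}.

\section{The Set-Up}

Throughout, $G$ is an oligomorphic group of permutations of a countable set $M$, and $k$ is a nonzero commutative ring. The stabilizer of a point or vector $x$ is denoted by $G_x$. For a subset $A$ of a $G$-set, $G_A$ is the pointwise stabilizer and $P_A$ is the setwise stabilizer. A subgroup of $G$ is \emph{open} if it contains $G_A$ for some finite $A\subset M$.

A $G$-set is \emph{finitary} if it has finitely many orbits and all stabilizers are open. Each orbit of such a set is a quotient of an orbit in some $M^n$. Hence finite products and invariant subsets of finitary sets are finitary, and an open subgroup has finitely many orbits on any finitary set. In particular, an open subgroup has finitely many double cosets.

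By $\LS$ we denote the category of $kG$-modules in which every vector has an open stabilizer. These modules are also called smooth. The category $\LS$ is a Grothendieck abelian category. An object is finitely generated if and only if it is a quotient of a permutation module $k[X]$ with $X$ finitary. It is then finitely generated over every open subgroup.

Let $\Omega$ be a $G$-set with open stabilizers. For an open subgroup $U$ put
$$[U]:=\{a\in\Omega\mid \text{the orbit } Ua \text{ is finite}\}.$$
This set grows when $U$ shrinks, and does not change on passing to an open subgroup of finite index. We call $G$ \emph{distributive} if $\Omega$ can be chosen so that, for all open subgroups $U$ and $U'$,
\begin{enumerate}[(D1)]
\item the set $[U]$ is finite, and $U$ has finite index in $P_{[U]}$;
\item $[U\cap U']=[U]\cup[U']$.
\end{enumerate}
Lemma \ref{lattice} explains the name. When $G$ is distributive we fix such a set $\Omega$. After removing $[G]$ from $\Omega$, we may and do assume that $[G]=\emptyset$.

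The sets $[U]$ are called \emph{closed}. By (D2), a finite union of closed sets is closed. By (D1), $[P_A]=A$ for a closed set $A$. If $b\in[U]$ then $[G_b]\subset[U\cap G_b]=[U]$. Thus
\begin{equation}\label{down}
b\in A\ \Longleftrightarrow\ [G_b]\subset A\qquad\text{for every closed set } A.
\end{equation}

The \emph{support} of a vector $v$ in an object of $\LS$ is the closed set $\supp v:=[G_v]$. We have $\supp(gv)=g\supp v$, and $\supp\varphi(v)\subset\supp v$ for any morphism $\varphi$.

\section{The category $\LS$}

In this section $G$ is an arbitrary oligomorphic group. We say that $W\in\LS$ is \emph{of type} $FP_\infty$ if the functors $\Ext^i_{\LS}(W,\cdot)$ commute with filtered direct limits for all $i\geq0$. By the five lemma, if two terms of a short exact sequence are of type $FP_\infty$, then so is the third.

The modules $k[X]$ are usually not projective. The following substitute is an instance of a standard property of coherent topoi \cite[Expos\'e VI]{SGA}. We include the proof.

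\begin{lemma}\label{perm}
If $X$ is finitary, then $k[X]$ is of type $FP_\infty$.
\end{lemma}
\begin{proof}
We have $\Hom(k[G/U],W)=W^U$ for an open subgroup $U$. Let $v\in\varinjlim W_\alpha$ be fixed by $U$, and lift it to a vector $v_\alpha$ fixed by an open subgroup $U'\subset U$. The group $U$ is generated by $U'$ and finitely many double coset representatives. Therefore $v_\alpha$ becomes $U$-invariant at some later stage. It follows that $\Hom(k[X],\cdot)$ commutes with filtered direct limits.

For a surjection $Y\to X$ of finitary sets, let $Y_j$ be the fibre product of $j+1$ copies of $Y$ over $X$. The sets $Y_j$ are finitary, and the complex
\begin{equation}\label{cech}
\dots\to k[Y_1]\to k[Y_0]\to k[X]\to0
\end{equation}
is exact. Call $W$ \emph{flabby} if $\Hom(\cdot,W)$ takes every complex (\ref{cech}) to an exact complex. Injective objects are flabby. By the previous paragraph, so are filtered direct limits of flabby objects.

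We claim that $\Ext^i(k[X],W)=0$ for $i>0$, $X$ finitary and $W$ flabby. We use induction on $i$. In the spectral sequence
$$E_1^{p,q}=\Ext^q(k[Y_p],W)\ \Longrightarrow\ \Ext^{p+q}(k[X],W)$$
the rows $0<q<i$ vanish, and the row $q=0$ is exact for $p>0$. Hence $\Ext^i(k[X],W)$ embeds in $\Ext^i(k[Y],W)$ for every $Y$. Now let $(J^\bullet,d)$ be an injective resolution of $W$. A class in $\Ext^i(k[X],W)$ is represented by a morphism $\varphi:k[X]\to dJ^{i-1}$. For one point $x$ in each orbit of $X$, choose $j_x\in J^{i-1}$ with $dj_x=\varphi(x)$. Let $Y$ be the union of the orbits of the pairs $(x,j_x)$. The class vanishes on $Y$, and the claim follows.

Finally, given a filtered system $W_\alpha$, take functorial injective resolutions $J_\alpha^\bullet$. Then $\varinjlim J^\bullet_\alpha$ is a flabby resolution of $\varinjlim W_\alpha$, so it computes $\Ext^i(k[X],\varinjlim W_\alpha)$. The statement now follows from the first paragraph.
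\end{proof}

\begin{lemma}\label{kernel}
Let $W\in\LS$ be finitely generated and let $K\subset W$ be a submodule. If $W/K$ is of type $FP_\infty$, then $K$ is finitely generated.
\end{lemma}
\begin{proof}
Write $W/K=\varinjlim W/K_\alpha$, where $K_\alpha$ runs over the finitely generated submodules of $K$. The identity of $W/K$ factors through some $W/K_\alpha$. The composition $W\to W/K\to W/K_\alpha$ and the projection $W\to W/K_\alpha$ become equal in the limit. Since $W$ is finitely generated, they become equal in some $W/K_\beta$. Hence $K=K_\beta$.
\end{proof}

\section{$\LS$: differences, induced modules and simple modules}

In this section $G$ is distributive and $k$ is noetherian.

\subsection{Difference operators}
Let $A$ be a closed set. Fix a minimal subset $\{a_1,\dots,a_m\}\subset A$ with $A=[G_{a_1}]\cup\dots\cup[G_{a_m}]$. By (\ref{down}), we have $a_i\notin[G_{a_j}]$ for $i\neq j$, and a closed set contains $A$ if and only if it contains every $a_i$.

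Given $g_1,\dots,g_m\in G$ and $J=\{j_1<\dots<j_s\}\subset\{1,\dots,m\}$, we write $g_J:=g_{j_s}\cdots g_{j_1}$ and
$$\partial:=(1-g_m)\cdots(1-g_1)=\sum_J(-1)^{|J|}g_J.$$
The next lemma plays the role of Proposition 4.2 of \cite{PS}. The essential point is that $m$ does not depend on $F$.

\begin{lemma}\label{diff}
Let $F$ be a finite set of vectors of $W\in\LS$. There exist $g_1,\dots,g_m\in G$ such that, for every $v\in F$:
\begin{enumerate}[(a)]
\item if $A\not\subset\supp v$, then $\partial v=0$;
\item $A\not\subset\supp(g_Jv)$ for all nonempty $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $F_0:=F$. We choose $g_1,\dots,g_m$ in turn, putting $F_i:=F_{i-1}\cup g_iF_{i-1}$. Let $U_i$ be the common stabilizer of the points $a_j$ for $j\neq i$ and of all vectors $w\in F_{i-1}$ with $a_i\notin\supp w$. By (D2), $a_i\notin[U_i]$, so the orbit $U_ia_i$ is infinite. Hence we can choose $g_i\in U_i$ with
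\begin{equation}\label{away}
g_i^{-1}a_i\notin\bigcup_{w\in F_{i-1}}\supp w.
\end{equation}

Let us prove (a). We have $a_i\notin\supp v$ for some $i$. The elements $g_1,\dots,g_{i-1}$ fix $a_i$. Therefore, for $J\subset\{1,\dots,i-1\}$, the vector $g_Jv$ lies in $F_{i-1}$ and its support omits $a_i$. So $g_i$ fixes all these vectors, and $(1-g_i)\cdots(1-g_1)v=0$.

For (b), let $i=\max J$. Then $g_Jv=g_iw$ with $w\in F_{i-1}$, and (\ref{away}) gives $a_i\notin\supp(g_iw)$.
\end{proof}

\subsection{The functors $\Phi_A$ and $D_A$}
For a closed set $A$ and $W\in\LS$ we set
$$\Phi_A(W):=\langle v\in W\mid A\not\subset\supp v\rangle_k,\qquad D_A(W):=W/\Phi_A(W).$$
These are functors from $\LS$ to $kP_A$-modules. Note that $D_\emptyset(W)=W$.

\begin{proposition}\label{exact}
The functors $\Phi_A$ and $D_A$ are exact.
\end{proposition}
\begin{proof}
It suffices to treat $\Phi_A$. Let $N\subset W$ be a submodule.

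Suppose that $v\in N\cap\Phi_A(W)$, and write $v=\sum w_j$ with $A\not\subset\supp w_j$. Apply Lemma \ref{diff} to the set consisting of $v$ and the $w_j$. Part (a) gives $\partial v=0$, so
$$v=-\sum_{J\neq\emptyset}(-1)^{|J|}g_Jv.$$
By part (b), the right-hand side lies in $\Phi_A(N)$. Thus $N\cap\Phi_A(W)=\Phi_A(N)$.

Next, let $\bar v\in W/N$ and $a\in A\setminus\supp\bar v$. Choose a preimage $v\in W$ of $\bar v$. The orbit $G_{\bar v}a$ is infinite, so $g^{-1}a\notin\supp v$ for some $g\in G_{\bar v}$. Then $gv$ is a preimage of $\bar v$ whose support omits $a$. Hence $\Phi_A(W)\to\Phi_A(W/N)$ is surjective.
\end{proof}

We say that $W$ has \emph{degree at most} $d$ if $D_A(W)=0$ for all closed sets $A$ with $|A|>d$. By Proposition \ref{exact}, this property passes to submodules and quotients. Only the zero module has degree at most $-1$.

If $W$ is generated by $v_1,\dots,v_r$ and $D_A(W)\neq0$, then $A\subset g\supp v_i$ for some $g\in G$ and some $i$. So for finitely generated $W$, the closed sets with $D_A(W)\neq0$ form finitely many orbits. In particular, $W$ has finite degree.

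A $kP_A$-module $E$ will be called \emph{small} if it is finitely generated over $k$ and some open subgroup of finite index in $P_A$ acts on it trivially.

\begin{lemma}\label{top}
Let $W$ be finitely generated of degree at most $|A|$. Then $D_A(W)$ is small.
\end{lemma}
\begin{proof}
The module $D_A(W)$ is finitely generated over $kP_A$. So it suffices to show that the stabilizer $H\subset P_A$ of the class $\bar v$ of any $v\in W$ has finite index in $P_A$. The subgroup $H$ is open and $[H]\supset A$. By (D1), we only need to check that $[H]=A$.

Let $b\notin A$. The closed set $B:=A\cup[G_b]$ is strictly larger than $A$, so $D_B(W)=0$. Hence $v=\sum w_j$ with $B\not\subset\supp w_j$. By (\ref{down}), each $w_j$ satisfies $A\not\subset\supp w_j$ or $b\notin\supp w_j$. Discard the vectors of the first kind, which vanish in $D_A(W)$. Then $H$ contains the intersection of $P_A$ with the stabilizers of the remaining $w_j$. By (D2), $b\notin[H]$.
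\end{proof}

\subsection{Induced modules}
For a closed set $A$ and a small $kP_A$-module $E$, put
$$I(A,E):=kG\otimes_{kP_A}E=\bigoplus_{B\in GA}E_B,\qquad E_{gA}:=g\otimes E.$$
We set $E_B:=0$ for closed sets $B$ outside the orbit $GA$.

\begin{lemma}\label{induced}
The module $I=I(A,E)$ is finitely generated, of type $FP_\infty$, and of degree at most $|A|$. If $|B|=|A|$, the projection $I\to E_B$ induces an isomorphism $D_B(I)\simeq E_B$.
\end{lemma}
\begin{proof}
The group $P_A$ acts on $E$ through a finite group $\Gamma=P_A/U$ with $U$ open. Since $k\Gamma$ is noetherian, $E$ has a resolution by free $k\Gamma$-modules of finite rank. Inducing it, we obtain a resolution of $I$ by finite sums of copies of $k[G/U]$. Lemma \ref{perm} and the spectral sequence of this resolution show that $I$ is of type $FP_\infty$.

A nonzero vector of $E_B$ has support $B$, because its stabilizer has finite index in $P_B$. This gives the bound on the degree, and shows that $E_C\subset\Phi_B(I)$ whenever $|B|=|A|$ and $C\neq B$. Conversely, the stabilizer of a vector $v\in I$ permutes the finitely many sets $C$ at which $v$ has a nonzero component. So all these sets lie in $\supp v$. Hence $\Phi_B(I)=\bigoplus_{C\neq B}E_C$.
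\end{proof}

\begin{proposition}\label{approx}
Let $W$ be finitely generated of degree at most $d$, where $d\geq0$. There is an exact sequence
\begin{equation}\label{sequence}
0\to K\to W\xrightarrow{\ \eta\ }I\to Q\to0,
\end{equation}
where $I$ is a finite direct sum of modules $I(A,E)$ with $|A|=d$, and $K$ and $Q$ have degree at most $d-1$.
\end{proposition}
\begin{proof}
Let $I:=\bigoplus_{|A|=d}D_A(W)$, with $g\in G$ acting by the natural maps $D_A(W)\to D_{gA}(W)$. Only finitely many orbits of closed sets contribute. So $I$ has the required form by Lemma \ref{top}.

A vector $v\in W$ has nonzero image in $D_A(W)$ only if $A\subset\supp v$. Hence the projections $W\to D_A(W)$ define a morphism $\eta:W\to I$. By Lemma \ref{induced}, $D_A(\eta)$ is an isomorphism for $|A|=d$. For $|A|>d$ its source and target are zero. The statement follows from Proposition \ref{exact}.
\end{proof}

\begin{theorem}\label{noeth}
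Let $G$ be distributive and $k$ noetherian. Every finitely generated object $W$ of $\LS$ is of type $FP_\infty$ and is noetherian.
\end{theorem}
\begin{proof}
We prove the first assertion by induction on the degree, starting from the zero module. Consider (\ref{sequence}). The module $Q$ is finitely generated, so it is of type $FP_\infty$ by induction. The same holds for $I$ by Lemma \ref{induced}, and hence for $\operatorname{im}\eta\simeq W/K$. Now Lemma \ref{kernel} shows that $K$ is finitely generated. By induction $K$ is of type $FP_\infty$, and therefore so is $W$.

For any submodule $N\subset W$, the first assertion applies to $W/N$. By Lemma \ref{kernel}, $N$ is finitely generated.
\end{proof}

\subsection{Simple modules and finite length}
In this subsection $k$ is a field.

\begin{lemma}\label{socle}
Let $E$ be a simple small $kP_A$-module. Then $I(A,E)$ has a unique simple submodule $L(A,E)$, and $I(A,E)/L(A,E)$ has degree at most $|A|-1$.
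\end{lemma}
\begin{proof}
Fix $0\neq e\in E=E_A$, and let $N$ be a nonzero submodule of $I(A,E)$. The projection of $N$ to $E_A$ is a nonzero $P_A$-submodule, so it equals $E_A$. By Lemma \ref{induced} and Proposition \ref{exact}, $I(A,E)/N$ has degree at most $|A|-1$.

Moreover, $N$ contains a vector $v=e+\sum_{B\neq A}e_B$ with $e_B\in E_B$. Apply Lemma \ref{diff} to the set of components of $v$. By part (a), $\partial e=\partial v\in N$. By part (b), the component of $\partial e$ in $E_A$ equals $e$. Thus $N$ contains a nonzero vector of the form
\begin{equation}\label{cube}
\sum_{J\subset\{1,\dots,m\}}(-1)^{|J|}x_J,\qquad x_J\in Ge.
\end{equation}

The set $(Ge)^{2^m}$ is finitary. Hence only finitely many submodules are generated by a single nonzero vector (\ref{cube}), and every nonzero submodule contains one of them. A minimal one among them is simple.

Two distinct simple submodules $L,L'$ would give an embedding of $D_A(L\oplus L')\simeq E\oplus E$ into $D_A(I(A,E))\simeq E$, which is impossible.
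\end{proof}

\begin{theorem}\label{finitelength}
Let $G$ be distributive and let $k$ be a field.
\begin{enumerate}[(a)]
\item Every finitely generated object of $\LS$ has finite length.
\item Every simple object of $\LS$ is isomorphic to $L(A,E)$ for a closed set $A$ and a simple small $kP_A$-module $E$. The pair $(A,E)$ is unique up to isomorphism and conjugation by $G$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) We use induction on the degree $d$ and the sequence (\ref{sequence}). The module $K$ is finitely generated by Theorem \ref{noeth}, so it has finite length. It remains to treat $I(A,E)$ with $|A|=d$. Since $E\mapsto I(A,E)$ is exact and $\dim E<\infty$, we may assume that $E$ is simple. Then $I(A,E)/L(A,E)$ has finite length by Lemma \ref{socle} and the induction hypothesis.

(b) Let $W$ be simple, and choose $A$ of maximal cardinality with $E':=D_A(W)\neq0$. A component of $\eta$ embeds $W$ into $I(A,E')$ and becomes an isomorphism under $D_A$. Let $E\subset E'$ be a simple submodule. By exactness, $D_A(W\cap I(A,E))=E\neq0$. Hence $W\subset I(A,E)$, and so $W=L(A,E)$.

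By Lemmas \ref{induced} and \ref{socle}, the closed sets $B$ of maximal cardinality with $D_B(L(A,E))\neq0$ are exactly the translates of $A$, and $D_A(L(A,E))\simeq E$. This proves uniqueness.
\end{proof}

\section{$\LS$ for homogeneous structures}

In this section $M$ is a countably categorical structure and $G=\Aut M$. We give two criteria for distributivity and apply them to question (b).

\begin{lemma}\label{primitive}
Assume that, for every finite $C\subset M$, each orbit of $G_C$ on $M\setminus C$ is infinite and primitive. Then $G$ is distributive, with $\Omega=M$.
\end{lemma}
\begin{proof}
Let $U$ be open, and let $A$ be a minimal finite set with $G_A\subset U$. Suppose that $G_B\subset U$ for a finite set $B$, and that there is a point $a\in A\setminus B$. Put $C:=A\setminus\{a\}$. Some element of $G_{B\cup C}$ moves $a$, so $U\cap G_C$ strictly contains $G_A$. By primitivity $G_C\subset U$, a contradiction.

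Hence $A$ is the least finite set with $G_A\subset U$. It follows that $G_A\subset U\subset P_A$ and $[U]=[G_A]=A$, which gives (D1). If $[U']=A'$, then $G_{A\cup A'}\subset U\cap U'$. So $[U\cap U']\subset A\cup A'$, which gives (D2).
\end{proof}

Recall that the open subgroups of $G$ are the stabilizers of imaginaries $e\in M^{\mathrm{eq}}$, and that the algebraic closure $\acl(e)\subset M^{\mathrm{eq}}$ meets each sort in a finite set. Let $\mathcal L$ be the set of all $\acl(e)$, ordered by inclusion. It has joins, given by $\acl(e)\vee\acl(e')=\acl(e,e')$.

\begin{lemma}\label{lattice}
If $\mathcal L$ is a distributive lattice with finite intervals, then $G$ is distributive.
\end{lemma}
\begin{proof}
The stabilizer of $\acl(e)$ permutes the finitely many elements of $\acl(e)$ in the sort of $e$. So it contains $G_e$ with finite index. Consequently, $x\in\mathcal L$ has a finite $G_e$-orbit if and only if $x\subset\acl(e)$.

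Let $\Omega$ be the set of join-irreducible elements of $\mathcal L$. Then $[G_e]$ is the finite set of join-irreducible elements below $\acl(e)$. Its join is $\acl(e)$, so $P_{[G_e]}$ is the stabilizer of $\acl(e)$. This proves (D1). In a distributive lattice, a join-irreducible element below $x\vee y$ lies below $x$ or below $y$. This proves (D2).
\end{proof}

We will use the following results from model theory. Let $M$ be homogeneous in a finite relational language, and assume that its theory is simple. Independence refers to forking in $M^{\mathrm{eq}}$.
\begin{enumerate}[(S1)]
\item The theory has finite SU-rank and is one-based: any two algebraically closed sets $A,B\subset M^{\mathrm{eq}}$ are independent over $A\cap B$. This is the theorem of Baldwin, Freitag and Mutchnik \cite{BFM}.
\item The theory, being one-based, has trivial dependence: if $A$ is independent over $D$ from each of $B$ and $C$, then it is independent over $D$ from $B\cup C$. See \cite[Section 2]{K}, where this is derived from work of Macpherson, of de Piro and Kim, and of Hart, Kim and Pillay.
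\end{enumerate}

\begin{theorem}\label{homog}
Let $M$ be one of the following structures:
\begin{enumerate}[(a)]
\item the Fra\"\i ss\'e limit of a free amalgamation class in a finite relational language, or its expansion by a generic linear order;
\item the generic partial order;
\item a homogeneous structure in a finite relational language whose theory is simple.
\end{enumerate}
Then the $\Aut M$-modules $k[M^n]$ have finite length for every field $k$, and are noetherian for every commutative noetherian ring $k$. The same holds for every structure interpretable in $M$ without parameters.
\end{theorem}
\begin{proof}
If $M'$ is interpretable in $M$, then $k[M'^{\,n}]$ is a finitely generated object of $\LS$, and its $\Aut M'$-submodules are $G$-submodules. So by Theorems \ref{noeth} and \ref{finitelength} it suffices to show that $G$ is distributive.

In cases (a) and (b) we use Lemma \ref{primitive}. Let $O$ be an orbit of $G_C$ on $M\setminus C$, and let $\sim$ be a $G_C$-invariant equivalence relation on $O$ other than equality. We write $Cx$ for $C\cup\{x\}$.

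(a) Call two distinct points $x,y\in O$ \emph{free} if no relation, apart from the order, holds on a tuple from $Cxy$ containing both of them. By homogeneity, the unordered free pairs form one $G_C$-orbit. Free amalgamation over $C$ shows that, for any finite subset of $O$, some point of $O$ is free from all its members. In particular, $O$ is infinite.

Take distinct points $a\sim b$. Amalgamating two copies of $Cab$ freely over $Ca$, we obtain a point $b'\sim a$ which is free from $b$. Thus one free pair is equivalent, and hence all free pairs are. Any two points of $O$ are free from a common third point, so $\sim$ has only one class.

(b) The $G_C$-orbit of a pair of points of $O$ is determined by the order relation between them. If $a\in O$, then replacing $a$ in $Ca$ by any finite poset again gives a poset. So $O$ contains a copy of every finite poset. In particular, $O$ is infinite, it contains an incomparable pair with a common upper bound, and it contains a comparable pair together with a point incomparable to both. Hence comparable pairs are equivalent if and only if incomparable pairs are. So $\sim$ has only one class.

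(c) Since $e$ has finite SU-rank, chains of algebraically closed subsets of $\acl(e)$ have bounded length. Therefore all such subsets belong to $\mathcal L$, and $\mathcal L$ is a lattice whose intervals have finite height.

Let $A,B,C\in\mathcal L$ and $D:=(A\cap B)\vee(A\cap C)$. Since $A\cap B\subset D\subset A$, property (S1) implies that $A$ is independent from $B$ over $D$. Likewise, $A$ is independent from $C$ over $D$. By (S2), $A$ is independent from $B\cup C$ over $D$, whence $A\cap(B\vee C)=D$. Thus $\mathcal L$ is distributive. A distributive lattice of finite height is finite, so Lemma \ref{lattice} applies.
\end{proof}

\section{A permutation module which is not noetherian}

In this final section $k$ is any nonzero commutative ring. We construct a group for which alternating sums of the shape (\ref{cube}), with different values of $m$, can be included in a submodule independently of one another.

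\subsection{The group}
A \emph{marked complex} is a finite nonempty set $A$ with two families of subsets $\Sigma_A\subset\Sigma'_A$ such that
\begin{enumerate}[(i)]
\item $\Sigma_A$ contains all singletons;
\item every proper subset of a member of $\Sigma'_A$ belongs to $\Sigma_A$.
\end{enumerate}
In other words, $\Sigma_A$ is a simplicial complex, and $\Sigma'_A$ is obtained from it by adding some of its minimal non-faces. A map $f:B\to A$ is a \emph{morphism} if $f(\Sigma_B)\subset\Sigma_A$ and $f(\Sigma'_B)\subset\Sigma'_A$. It is a \emph{quotient map} if both inclusions are equalities. By (ii), for any morphism $f$,
\begin{equation}\label{collapse}
F\in\Sigma'_B,\quad f(F)\notin\Sigma_A\quad\Longrightarrow\quad f\text{ is injective on }F.
\end{equation}

Any surjection $f$ from a marked complex $B$ onto a set $A$ is a quotient map for a unique structure of marked complex on $A$. Indeed, a proper subset $S$ of $f(F)$ is the image of the proper subset $F\cap f^{-1}(S)$ of $F$.

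\begin{lemma}\label{amalg}
For quotient maps $p:B\to A$ and $q:C\to A$, there exist a marked complex $D$ and quotient maps $p':D\to B$, $q':D\to C$ with $pp'=qq'$.
\end{lemma}
\begin{proof}
Regard each nonempty $F\in\Sigma'_B$ as a marked complex with $\Sigma'_F:=2^F$ and $\Sigma_F:=\Sigma_B\cap2^F$. The inclusion $F\to B$ is a morphism. Choose $F^*\in\Sigma'_C$ with $q(F^*)=p(F)$, taking $F^*\in\Sigma_C$ if $p(F)\in\Sigma_A$. Choose also a map $s:F\to F^*\subset C$ with $qs=p|_F$.

We claim that $s$ is a morphism. This is clear if $p(F)\in\Sigma_A$. Otherwise $F\notin\Sigma_B$, and $s$ is injective by (\ref{collapse}). Then the members of $\Sigma_F$ are proper subsets of $F$, and $s$ maps them to proper subsets of $F^*$. These lie in $\Sigma_C$, which proves the claim.

Thus $F$ has morphisms to $B$ and $C$ which agree over $A$. By symmetry, so does every nonempty member of $\Sigma'_C$. Let $D$ be the disjoint union of all these marked complexes, with $\Sigma_D$ and $\Sigma'_D$ the unions of the corresponding families. The resulting morphisms to $B$ and $C$ are quotient maps by construction.
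\end{proof}

To a marked complex $A$ we attach the Boolean algebra $2^A$, equipped with relations $R_n$ and $R'_n$ for $n\geq1$. By definition, $R_n(b_1,\dots,b_n)$ holds if some member of $\Sigma_A$ meets every $b_i$. The relation $R'_n$ is defined in the same way using $\Sigma'_A$. The embeddings $2^A\to2^B$ of these structures are exactly the maps $b\mapsto f^{-1}(b)$, where $f:B\to A$ is a quotient map.

This class of finite structures is closed under substructures, and it has the amalgamation property by Lemma \ref{amalg}. It has the joint embedding property because the one-point complex is a quotient of every marked complex. By Fra\"\i ss\'e's theorem \cite[Theorem 7.1.2]{H}, there is a countable structure $\mathbb B$ whose finitely generated substructures are, up to isomorphism, the members of this class, and in which every isomorphism between finite substructures extends to an automorphism.

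An $n$-tuple in $\mathbb B$ generates a subalgebra with at most $2^n$ atoms, and a finite set carries only finitely many structures of marked complex. Hence $G:=\Aut\mathbb B$ acts oligomorphically on $\mathbb B$.

\subsection{The submodules}
We write $\mathbf e_b$ for the basis vector of $k[\mathbb B]$ corresponding to $b\in\mathbb B$.

\begin{theorem}\label{counter}
There are $G$-submodules $N_T\subset k[\mathbb B]$, indexed by the subsets $T\subset\{2,3,\dots\}$, such that $N_T\subset N_{T'}$ if and only if $T\subset T'$. In particular, $k[\mathbb B]$ satisfies neither the ascending nor the descending chain condition.
\end{theorem}
\begin{proof}
For a marked complex $A$, put
$$Z_T(A):=\Sigma_A\cup\{F\in\Sigma'_A\mid |F|\notin T\}.$$
We claim that $f(Z_T(B))=Z_T(A)$ for every quotient map $f:B\to A$. Both sides contain $\Sigma_A=f(\Sigma_B)$ and lie in $\Sigma'_A$. A set $S\in\Sigma'_A\setminus\Sigma_A$ is the image of at least one $F\in\Sigma'_B$. Every such $F$ lies outside $\Sigma_B$ and satisfies $|F|=|S|$ by (\ref{collapse}). So $S$ belongs to either side exactly when $|S|\notin T$. This proves the claim.

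For $F\subset A$, define a linear form $\chi_F$ on $k[2^A]$ by setting $\chi_F(\mathbf e_b):=1$ if $F\subset b$, and $\chi_F(\mathbf e_b):=0$ otherwise. Let
$$N_T(A):=\{v\in k[2^A]\mid \chi_F(v)=0\ \text{ for all }F\in Z_T(A)\}.$$
If $f:B\to A$ is a quotient map and $F\subset B$, then $\chi_F$ restricts to $\chi_{f(F)}$ on $k[2^A]\subset k[2^B]$. By the claim,
\begin{equation}\label{compatible}
N_T(B)\cap k[2^A]=N_T(A).
\end{equation}

The finite subalgebras of $\mathbb B$ form a directed system. Each has the form $2^A$, where $A$ is the marked complex of its atoms. Let $N_T$ be the union of the corresponding spaces $N_T(A)$. By (\ref{compatible}), $N_T$ is a $k$-submodule of $k[\mathbb B]$ with $N_T\cap k[2^A]=N_T(A)$. It is $G$-stable, and $T\subset T'$ implies $N_T\subset N_{T'}$.

For $n\geq2$, let $A_n$ be an $n$-element set, with $\Sigma'_{A_n}$ the family of all subsets and $\Sigma_{A_n}$ the family of proper subsets. Embed $2^{A_n}$ into $\mathbb B$, and set
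$$v_n:=\sum_{b\subset A_n}(-1)^{n-|b|}\mathbf e_b.$$
Then $\chi_{A_n}(v_n)=1$, and $\chi_F(v_n)=0$ for every proper subset $F\subset A_n$. Hence $v_n\in N_T$ if and only if $A_n\notin Z_T(A_n)$, that is, if and only if $n\in T$. The statement follows.
\end{proof}

\begin{corollary}
For every $k$ there is a transitive oligomorphic group, acting on a countable set $X$, such that the cyclic module $k[X]$ is not noetherian.
\end{corollary}
\begin{proof}
The module $k[\mathbb B]$ is the direct sum of the modules $k[X]$ over the finitely many orbits $X\subset\mathbb B$. At least one summand is not noetherian.
\end{proof}

A nice enumeration $x_0,x_1,\dots$ of a structure, in the sense of \cite{AZ}, has in particular the following property. Every infinite set of indices contains a pair $i<j$ for which some automorphism $g$ satisfies
\begin{equation}\label{nice}
gx_i=x_j,\qquad g\{x_0,\dots,x_{i-1}\}\subset\{x_0,\dots,x_{j-1}\}.
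\end{equation}

\begin{corollary}
The countably categorical structure $\mathbb B$ has no nice enumeration.
\end{corollary}
\begin{proof}
We use the usual leading term argument, cf.\ \cite{CE}. Assume that $x_0,x_1,\dots$ is a nice enumeration. Let $k$ be a field, and let $N_1\subsetneq N_2\subsetneq\dots$ be submodules of $k[\mathbb B]$. Choose $w_r\in N_{r+1}\setminus N_r$ so that the largest index $i_r$ occurring in $w_r$ is as small as possible, and normalize its coefficient to be $1$.

If $i_r=i_s$ for some $r<s$, then $w_s-w_r$ contradicts the choice of $w_s$. So the $i_r$ are distinct, and they have an increasing subsequence. Hence (\ref{nice}) holds with $i=i_r$ and $j=i_s$ for some $r<s$. Then $w_s-gw_r$ lies in $N_{s+1}\setminus N_s$ and involves only indices smaller than $i_s$, a contradiction.
\end{proof}

\end{document}
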